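\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks,citecolor=red,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{remark}{Remark}
\newcommand{\PSH}{\operatorname{PSH}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\bC}{\mathbb C}
\newcommand{\bg}{\overline g}

\begin{document}

\title{The Shafarevich Problem for Carath\'eodory Hyperbolic Manifolds and for Coverings with Enough Lipschitz Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
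\maketitle

\begin{abstract}
{\it Let $M$ be a Galois covering of a compact complex space. We prove that $M$ is Stein and hyperconvex if its bounded holomorphic functions separate points locally. This answers the question of Shafarevich for Carath\'eodory hyperbolic coverings, with no hypothesis of completeness on the Carath\'eodory distance and no K\"ahler hypothesis on the base. For Steinness it is enough to have locally separating Lipschitz pluriharmonic functions, and the base need only be weakly $1$-complete.}
\end{abstract}

\section*{Introduction}

A bounded domain in $\bC^n$ which covers a compact manifold is Stein, by a theorem of Siegel \cite{Sie}. Shafarevich \cite[IX.4.3]{Sha} asked whether the universal covering of every projective manifold is holomorphically convex. The answer is positive when the fundamental group is linear \cite{Eys,EKPR}. Counterexamples were recently announced, among them a fourfold whose universal covering has no compact subvariety of positive dimension and is not Stein \cite{OA1,OA2}. The problem is therefore to find which hypotheses force convexity.

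The intrinsic counterpart of a bounded domain is a manifold with many bounded holomorphic functions. For a family $\cF$ of functions on a complex space $M$, the \textit{level set} of $\cF$ through $x$ is
\[
Z_x=\{y\in M : f(y)=f(x)\ \text{for all } f\in\cF\}.
\]
We call $\cF$ \textit{locally separating} if all its level sets are discrete. There are two notions of \textit{Carath\'eodory hyperbolicity} in use. One requires the Carath\'eodory pseudo-distance to be a distance \cite{Kob}, and the other requires the infinitesimal Carath\'eodory pseudo-metric to be nondegenerate \cite{WY}. Under either of them the bounded holomorphic functions are locally separating. For this class the question of Shafarevich takes the following form.

\begin{question}\label{ques}
Is a Carath\'eodory hyperbolic Galois covering of a compact complex manifold Stein?
\end{question}

Wong and Yeung \cite[Corollary 1.4, Proposition 1.5]{WY} prove that a Carath\'eodory hyperbolic manifold is Stein and hyperconvex if its Carath\'eodory distance is also complete. They use completeness in the sense that closed balls are compact. A compact quotient does not obviously provide this property, because the Carath\'eodory distance is not a length distance. To our knowledge Question \ref{ques} has remained open, even over a projective base. Our first result answers it.

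\begin{theorem}\label{cara}
Let $M$ be a Galois covering of a compact complex space. Suppose that the bounded holomorphic functions on $M$, or more generally the bounded pluriharmonic functions, are locally separating. Then $M$ is Stein and hyperconvex.
\end{theorem}

\noindent
In particular, if some covering of a compact complex space $X$ is Carath\'eodory hyperbolic, then the universal covering of $X$ is Stein and hyperconvex. A Stein manifold has a complete K\"ahler metric, so the $L^2$-method of \cite{WY} becomes available without any assumption on the base.

\begin{corollary}\label{ample}
If the base $X$ in Theorem \ref{cara} is smooth, then $K_X$ is ample.
\end{corollary}

Boundedness of the functions is needed only for hyperconvexity. Let $G$ be the deck group. We call a function $h$ on $M$ \textit{Lipschitz} if
\begin{equation}\label{lip}
\sup_{\gamma\in G}\ \osc_{\gamma A}h<\infty\qquad\text{for every compact } A\subset M,
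\end{equation}
where $\osc_Eh=\sup_{x,y\in E}|h(x)-h(y)|$. Bounded functions and continuous $G$-invariant functions are Lipschitz. Over a compact manifold, a pluriharmonic function satisfies \eqref{lip} exactly when its gradient is bounded for a lifted metric. A complex space is \textit{weakly $1$-complete} if it has a continuous plurisubharmonic exhaustion. Compact spaces and holomorphically convex spaces are examples.

\begin{theorem}[Main Theorem]\label{main}
Let $M$ be a Galois covering of a weakly $1$-complete complex space.
\begin{enumerate}
\item If the Lipschitz pluriharmonic functions on $M$ are locally separating, then $M$ is Stein.
\item If the level sets of the Lipschitz holomorphic functions on $M$ have compact connected components, then $M$ is holomorphically convex.
\end{enumerate}
\end{theorem}

\noindent
Since the base may be noncompact, this can be combined with the known results on linear representations. Bounded functions are then needed only in the directions which the representations do not see (Corollary \ref{mixed}). The theorem also applies to equivariant pluriharmonic maps into arbitrary Banach spaces (Corollary \ref{banach}). The Hopf surface shows that Lipschitz functions cannot be replaced by functions of exponential growth.
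\bigskip

Here is the idea of the proof. In \cite{WY}, bounded holomorphic functions are turned into positivity in two ways. Their squares are summed to give a bounded strictly plurisubharmonic function, and they bound the Bergman metric from below through the comparison theorem of Lu and Hahn \cite{Lu,Hahn}. The second mechanism rests on multiplying an extremal form by a bounded function. We apply it to a different extremal problem. Given a compact set $K$, we take a probability measure $\nu$ with compact support spread around $K$, and replace the logarithm of the Bergman kernel by
\[
\psi(x)=\sup\Big\{h(x) : h \text{ pluriharmonic},\ \int e^h\,d\nu\le 1\Big\}.
\]
This is a function, not a metric on $K_M$, and it is bounded on the plurisubharmonic hull $\widehat K$. Perturbing a nearly extremal $h$ by Lipschitz functions shows that $\psi$ is strictly plurisubharmonic at a fixed scale, uniformly along $\widehat K$. By the local maximum principle, a point of $\widehat K$ far from $K$ would then start a long chain in $\widehat K$ along which $\psi$ rises by a fixed amount at each step. Hence $\widehat K$ is compact. A truncated version of the argument has constants independent of $K$ and gives hyperconvexity.
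\bigskip

We now describe the closest earlier work. Carlson and Harvey \cite{CH} extended Siegel's theorem to domains in Stein manifolds which cover a Moishezon space. Both results use an ambient space of the same dimension, which is missing here. The class in Question \ref{ques} is much larger than that of bounded domains: Lin and Zaidenberg \cite{LZ} construct members with solvable deck group. Positivity of the canonical bundle of compact quotients is studied in \cite{Kik,BD,WY}. For holomorphic functions Corollary \ref{ample} is essentially contained in that literature, and its new content is the pluriharmonic case over a base not assumed K\"ahler. The Stein criteria of Napier \cite{Nap} and Eyssidieux \cite{Eys} start from a plurisubharmonic function with uniformly positive Levi form. In \cite{Eys} this function comes from harmonic maps into spaces of nonpositive curvature, and no such target is given in our setting.

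Three classical ideas enter the proof. Lemma \ref{locmax} is a version of Rossi's local maximum principle \cite{Ros}, and Lemma \ref{hoef} is Hoeffding's inequality \cite{Hoe}. The function $\psi$ is the convex dual of a relative entropy, and the counting of steps was suggested by the entropy criterion for bounded harmonic functions on coverings \cite{Kai}.

We do not claim that the Carath\'eodory distance in Theorem \ref{cara} has compact balls. We also leave open whether a bounded strictly plurisubharmonic function alone makes a covering of a compact manifold Stein.

\tableofcontents

\section{Pluriharmonic functions and pseudoconvexity}

\subsection{Conventions}

Complex spaces are reduced, connected and of positive finite dimension, with countable topology. A real function is \textit{pluriharmonic} if it is locally the real part of a holomorphic function. We write $\PSH(M)$ for the set of \textit{continuous} plurisubharmonic functions on $M$. Such a function is \textit{strictly} plurisubharmonic if locally it stays plurisubharmonic after subtracting a small multiple of $|z|^2$, where $z$ is a local embedding. The space $M$ is \textit{hyperconvex} if there is a negative $\rho\in\PSH(M)$ such that $\{\rho\le c\}$ is compact for every $c<0$.

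We use the maximum principle and the following standard facts.
\begin{itemize}
\item[(a)] A continuous function is plurisubharmonic if and only if it is subharmonic along every holomorphic disk \cite{FN}.
\item[(b)] Let $U\subset M$ be open and $u\in\PSH(M)$. Let $v$ be continuous and plurisubharmonic near $\overline U$, with $v<u$ on $\partial U$. Then the function equal to $\max(u,v)$ on $U$ and to $u$ elsewhere belongs to $\PSH(M)$.
\item[(c)] A complex space with a continuous strictly plurisubharmonic exhaustion is Stein \cite{Nar}.
\end{itemize}
Throughout this section $M$ is noncompact.

\subsection{The pseudo-distance of a family}

\begin{definition}
A nonempty family $\cB$ of pluriharmonic functions on $M$ is admissible if $\sup_{g\in\cB}\osc_Ag<\infty$ for every compact $A\subset M$. We then put
\[
\delta(x,y)=\sup_{g\in\cB}|g(x)-g(y)|,
\]
and let $U(x,\varepsilon)$ be the connected component of $\{y:\delta(x,y)<\varepsilon\}$ containing $x$.
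\end{definition}

The pseudo-distance $\delta$ is finite and continuous. On a manifold this follows from the gradient estimate for harmonic functions. In general, take a resolution of singularities $\tau:M'\to M$. Then $\delta\circ(\tau\times\tau)$ is continuous, and $\tau\times\tau$ is a quotient map because it is proper and surjective. Since $M$ is locally connected, $U(x,\varepsilon)$ is open and
\begin{equation}\label{bdry}
\delta(x,y)=\varepsilon\qquad\text{for all } y\in\partial U(x,\varepsilon).
\end{equation}

\begin{definition}
Let $Y\subset M$ be closed and $\varepsilon>0$. We say that $\cB$ is $\varepsilon$-proper along $Y$ if $U(x,3\varepsilon)$ is relatively compact in $M$ for every $x\in Y$.
\end{definition}

\noindent
This condition is preserved when $\varepsilon$ is decreased. It concerns only one component of each small ball, so the balls themselves may be noncompact.

\begin{lemma}\label{steps}
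Let $\cB$ be $\varepsilon$-proper along $Y$ and let $K\subset Y$ be compact. There are compact sets $K=K_0\subset K_1\subset\cdots\subset Y$ such that
\[
\overline{U(x,\varepsilon)}\cap K_j=\emptyset\qquad\text{for all } x\in Y\setminus K_{j+1}.
\]
\end{lemma}

\begin{proof}
Given $K_j$, let $K_{j+1}$ be the closure of the set of $x\in Y$ for which $\overline{U(x,\varepsilon)}$ meets $K_j$. It contains $K_j$, and we must show that it is compact. Cover $K_j$ by finitely many sets $U(a_i,\varepsilon)$ with $a_i\in K_j$. If $\overline{U(x,\varepsilon)}$ meets $U(a_i,\varepsilon)$, the union of these two sets is connected and lies in $\{\delta(a_i,\cdot)<3\varepsilon\}$. Hence $x\in U(a_i,3\varepsilon)$, which is relatively compact.
\end{proof}

\subsection{Strictly plurisubharmonic functions}

The next statement is the analogue of \cite[Theorem 0.1]{WY} in our setting. A maximum takes the place of the Jacobian condition used there.

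\begin{proposition}\label{strict}
Let $\cF$ be a locally separating family of pluriharmonic functions on $M$. Then $M$ has a continuous strictly plurisubharmonic function $\varphi\ge0$. If each member of $\cF$ is bounded, $\varphi$ can be chosen bounded.
\end{proposition}

\begin{proof}
Fix $x\in M$ and a local embedding $z$ with $z(x)=0$. For small $r>0$, the neighborhood $V=\{|z|<r\}$ has compact boundary disjoint from the level set $Z_x$. So there are finitely many $g_i\in\cF$ and a number $c>0$ such that
\[
p:=\sum_i\big(g_i-g_i(x)\big)^2>2c\qquad\text{on }\partial V.
\]
The function $p$ is plurisubharmonic. Let $p_x$ be equal to $\max(p,\,c+c|z|^2/r^2)$ on $V$ and to $p$ elsewhere. By (b), $p_x\in\PSH(M)$. It is strictly plurisubharmonic near $x$, because $p(x)=0<c$. It is bounded if the $g_i$ are.

Choose a sequence $x_j$ for which these neighborhoods of strict plurisubharmonicity cover $M$. Put $\varphi=\sum c_jp_{x_j}$, with $c_j>0$ so small that the series converges locally uniformly, and uniformly in the bounded case.
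\end{proof}

\subsection{Three lemmas}

For a compact set $K\subset M$ and $0<b\le\infty$, put
\[
\cU_b=\{u\in\PSH(M): u\le0 \text{ on } K,\ u\le b \text{ on } M\},\qquad w_b=\sup_{u\in\cU_b}u.
\]
The function $w_b$ is lower semicontinuous, with values in $[0,b]$. The function $w_\infty$ vanishes on the hull
\[
\widehat K=\{x\in M: u(x)\le\max_Ku\ \text{for all } u\in\PSH(M)\}
\]
and equals $+\infty$ elsewhere. The family $\cU_b$ is closed under finite maxima. Consequently, a continuous function which is $<w_b$ on a compact set is smaller there than a single member of $\cU_b$.

\begin{lemma}\label{locmax}
Let $U$ be a connected relatively compact open set with $\overline U\cap K=\emptyset$. Let $h$ be pluriharmonic on $M$, and let $x\in U$ with $w_b(x)<\infty$. Then there is $y\in\partial U$ with
\[
h(y)-w_b(y)\ge h(x)-w_b(x).
\]
\end{lemma}

\begin{proof}
The boundary $\partial U$ is compact and nonempty, and $h-w_b$ is upper semicontinuous. If the lemma fails, there is therefore a real number $a$ with
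\[
\max_{\partial U}(h-w_b)<a<h(x)-w_b(x).
\]
Choose $u\in\cU_b$ with $h-a<u$ on $\partial U$. By the maximum principle, $h-a\le b$ on $U$. By (b), the function equal to $\max(u,h-a)$ on $U$ and to $u$ elsewhere lies in $\cU_b$. Hence $h(x)-a\le w_b(x)$, a contradiction.
\end{proof}

\begin{lemma}\label{measure}
For every compact $K\subset M$ there are a compactly supported probability measure $\nu$ on $M$ and a constant $C\ge1$ with the following property. Every pluriharmonic $h$ with $\int e^h d\nu\le1$ satisfies $h\le C$ on $K$.
\end{lemma}

\begin{proof}
Let $\tau:M'\to M$ be a resolution. Cover $\tau^{-1}(K)$ by finitely many coordinate balls whose doubles are relatively compact in their charts. Let $\nu$ be the image under $\tau$ of the normalized sum of the Lebesgue measures on the doubled balls. Now apply the sub-mean value inequality to $e^{h\circ\tau}$.
\end{proof}

\begin{lemma}\label{hoef}
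Let $\nu$ be a compactly supported probability measure, and let $g,h$ be continuous with $\int e^hd\nu\le1$. Suppose that $|g-m|\le D$ on the support of $\nu$, for some constants $m$ and $D$. Put $\bg=\int g\,e^hd\nu\big/\int e^hd\nu$. Then
\[
\int \exp\Big(h+t(g-\bg)-\tfrac12D^2t^2\Big)\,d\nu\le1\qquad\text{for all } t\in\mathbb R.
\]
\end{lemma}

\begin{proof}
Let $L(t)=\log\int e^{h+t(g-\bg)}d\nu$. Then $L(0)\le0$ and $L'(0)=0$. Moreover $L''(t)$ is the variance of $g$ for a probability measure with the same support as $\nu$, so $L''\le D^2$. Thus $L(t)\le D^2t^2/2$.
\end{proof}

\subsection{Compactness of hulls}

\begin{proposition}\label{hull}
Let $K\subset M$ be compact. Suppose that some admissible family $\cB$ is $\varepsilon$-proper along $\widehat K$, for some $\varepsilon>0$. Then $\widehat K$ is compact.
\end{proposition}

\begin{proof}
Take $\nu$ and $C$ from Lemma \ref{measure}, and define
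\[
\cH=\Big\{h\text{ pluriharmonic on } M:\int e^hd\nu\le1\Big\},\qquad \psi=\sup_{h\in\cH}h.
\]
Since $0\in\cH$, and each $h\in\cH$ is at most $C$ on $K$, we have
\begin{equation}\label{bounds}
0\le\psi\le C\qquad\text{on }\widehat K.
\end{equation}
No regularity of $\psi$ will be needed. Let $D>0$ be an upper bound for the $\delta$-diameter of the support of $\nu$, and put $\eta=\varepsilon^2/(32D^2)$.

\smallskip\noindent
\underline{\textsc{Claim}}. Let $x\in\widehat K$, and suppose that the closure of $U=U(x,\varepsilon)$ does not meet $K$. Then there is $y\in\widehat K\cap\partial U$ with $\psi(y)\ge\psi(x)+8\eta$.
\smallskip

Choose $h\in\cH$ with $h(x)\ge\psi(x)-\eta$. For $g\in\cB$ and $t\in\mathbb R$, Lemma \ref{hoef} shows that $h+t(g-\bg)-D^2t^2/2$ lies in $\cH$. Maximizing over $t$ at a given point $y$, we get
\begin{equation}\label{key}
\psi(y)\ge h(y)+\frac{(g(y)-\bg)^2}{2D^2}\qquad\text{for all } y\in M,\ g\in\cB.
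\end{equation}
At $y=x$ this gives $(g(x)-\bg)^2\le2D^2\eta$. So $|g(x)-\bg|\le\varepsilon/4$ for every $g\in\cB$. For $y\in\partial U$, it follows from \eqref{bdry} that $\sup_{g\in\cB}|g(y)-\bg|\ge3\varepsilon/4$. Then \eqref{key} yields
\[
\psi(y)\ge h(y)+9\eta\qquad\text{for all } y\in\partial U.
\]
Lemma \ref{locmax} with $b=\infty$ provides $y\in\widehat K\cap\partial U$ with $h(y)\ge h(x)\ge\psi(x)-\eta$. This proves the Claim.

Let $K_j$ be the sets of Lemma \ref{steps} for $Y=\widehat K$, and suppose that $x_0\in\widehat K\setminus K_N$. We can apply the Claim $N$ times in succession. This gives points $x_i\in\widehat K\setminus K_{N-i}$, for $1\le i\le N$, with $\psi(x_i)\ge\psi(x_{i-1})+8\eta$. By \eqref{bounds}, $8\eta N\le C$. Thus the closed set $\widehat K$ lies in $K_N$ as soon as $N>C/(8\eta)$.
\end{proof}

\begin{lemma}\label{exh}
If $\widehat K$ is compact for every compact $K\subset M$, then $M$ is weakly $1$-complete.
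\end{lemma}

\begin{proof}
Let $W\supset\widehat K$ be open and relatively compact. Choose $u\in\cU_\infty$ with $u\ge0$ on $M$ and $u>1$ on $\partial W$. Replace $u$ by $\max(u,1)$ outside $\overline W$, using (b). We obtain $u_K\in\PSH(M)$ with $u_K\ge0$, $u_K=0$ on $K$, and $u_K\ge1$ outside $W$. If $Q_j$ are increasing compact sets whose interiors cover $M$, the locally finite sum $\sum_ju_{Q_j}$ is an exhaustion.
\end{proof}

\subsection{Bounded exhaustion functions}

For bounded families we truncate the class $\cH$. The point of the next lemma is that $\theta$ does not depend on $K$.

\begin{lemma}\label{uniform}
Let $\cB$ be a family of pluriharmonic functions with $|g|\le1$ for all $g\in\cB$. Suppose that $\cB$ is $\varepsilon$-proper along $M$, where $\varepsilon\le1$. Then there is $\theta\in(0,\frac12)$, depending only on $\varepsilon$, with the following property. For every compact $K$ there is $u\in\PSH(M)$ such that
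\[
0\le u\le\tfrac12,\qquad u=0\ \text{on } K,\qquad u\ge\theta\ \text{outside a compact set}.
\]
\end{lemma}

\begin{proof}
Take $\nu$ and $C$ from Lemma \ref{measure}, and put
\[
\eta=\frac{\varepsilon^2}{128},\qquad \Lambda=\frac{12C}{\eta},\qquad \lambda=\frac{\Lambda}{\Lambda+4}\ge\frac12,\qquad w=w_{2\Lambda}.
\]
This time we define
\[
\cH=\Big\{h\text{ pluriharmonic on }M:\int e^hd\nu\le1,\ \ h\le\Lambda\text{ on } M\Big\},\qquad\psi=\sup_{h\in\cH}h.
\]
If $h\in\cH$, then $2(h-C)\in\cU_{2\Lambda}$. Hence $0\le\psi\le C+w/2$. Put
\[
\Phi=\psi-w,\qquad \Sigma=\{\Phi\ge-C\}.
\]
Then $\Phi\le C$ on $M$, and $\{w\le C\}\subset\Sigma$. On $\Sigma$ we have $w\le\psi+C\le2C+w/2$. It follows that $w\le4C$ and $\psi\le3C$ on $\Sigma$.

\smallskip\noindent
\underline{\textsc{Claim}}. Let $x\in\Sigma$, and suppose that the closure of $U=U(x,\varepsilon)$ does not meet $K$. Then there is $y\in\partial U$ with $\Phi(y)\ge\Phi(x)+16\eta$. In particular $y\in\Sigma$.
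\smallskip

Choose $h\in\cH$ with $h(x)\ge\psi(x)-\eta$. Then
\begin{equation}\label{near}
\psi(x)-\lambda h(x)\le(1-\lambda)\psi(x)+\eta\le\frac{4}{\Lambda}\cdot3C+\eta=2\eta.
\end{equation}
Let $g\in\cB$ and $|t|\le2$, and consider $h_t=h+t(g-\bg)-t^2/2$. We have $h_t\le\Lambda+4$. Lemma \ref{hoef} with $D=1$ gives $\int e^{h_t}d\nu\le1$, so $\int e^{\lambda h_t}d\nu\le1$ by Jensen's inequality. Thus $\lambda h_t\in\cH$. At a given point $y$ we take $t=g(y)-\bg\in[-2,2]$ and obtain
\begin{equation}\label{key2}
\psi(y)\ge\lambda h(y)+\tfrac14(g(y)-\bg)^2\qquad\text{for all } y\in M,\ g\in\cB.
\end{equation}
At $y=x$, \eqref{near} and \eqref{key2} give $(g(x)-\bg)^2\le8\eta$, that is, $|g(x)-\bg|\le\varepsilon/4$. By \eqref{bdry} and \eqref{key2},
\[
\psi(y)\ge\lambda h(y)+\frac{9\varepsilon^2}{64}=\lambda h(y)+18\eta\qquad\text{for all } y\in\partial U.
\]
Apply Lemma \ref{locmax} to $\lambda h$, with $b=2\Lambda$. In view of \eqref{near}, we get $y\in\partial U$ with
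\[
\lambda h(y)-w(y)\ge\lambda h(x)-w(x)\ge\Phi(x)-2\eta.
\]
The last two inequalities prove the Claim.

Let $K_j$ be the sets of Lemma \ref{steps} for $Y=M$. Starting from a point of $\Sigma\setminus K_N$, we can apply the Claim $N$ times, and so $-C+16\eta N\le C$. Therefore $\Sigma$ is relatively compact, and so is $\{w\le C\}$.

Choose a relatively compact open set $W\supset\{w\le C\}$, and $u\in\cU_{2\Lambda}$ with $u\ge0$ on $M$ and $u>C$ on $\partial W$. Replace $u$ by $\max(u,C)$ outside $\overline W$ and divide by $4\Lambda$. This gives the required function, with $\theta=C/(4\Lambda)=\eta/48$.
\end{proof}

\begin{proposition}\label{hyper}
Under the hypotheses of Lemma \ref{uniform}, $M$ is hyperconvex.
\end{proposition}

\begin{proof}
Using Lemma \ref{uniform} repeatedly, choose compact sets
\[
\emptyset=L_0\subset Q_0\subset L_1\subset Q_1\subset\cdots
\]
which exhaust $M$, with $L_j$ in the interior of $Q_j$, together with functions $u_j\in\PSH(M)$ such that
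\[
0\le u_j\le\tfrac12,\qquad u_j=0\ \text{on } Q_j,\qquad u_j\ge\theta\ \text{outside } L_{j+1}.
\]
Put $v_j=(1-\theta)^j(u_j-1)$. Then $-(1-\theta)^j\le v_j<0$ on $M$, and for $j\ge1$ we have
\begin{equation}\label{overlap}
v_j=-(1-\theta)^j\le v_{j-1}\qquad\text{on } Q_j\setminus L_j.
\end{equation}
Let $\rho_0=v_0$. Inductively, let $\rho_j$ be $\rho_{j-1}$ on the interior of $Q_j$, and $\max(\rho_{j-1},v_j)$ outside $L_j$. Since $\rho_{j-1}\ge v_{j-1}$ outside $L_{j-1}$, the two definitions agree on the overlap by \eqref{overlap}.

The sequence $\rho_j$ is increasing and locally stationary. Its limit $\rho$ is therefore a negative member of $\PSH(M)$. Finally, $\rho\ge-(1-\theta)^j$ outside $L_j$ for every $j$.
\end{proof}

\section{Convexity properties of coverings}

\subsection{Uniformity from a group action}

Let $G$ be a group of automorphisms of $M$. It need not act freely or properly. Lipschitz functions are defined by \eqref{lip}. We call a set $Y\subset M$ \textit{$G$-bounded} if $Y\subset G\cdot A$ for some compact $A\subset M$.

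\begin{lemma}\label{proper}
Let $M$ be noncompact, and let $\cB$ be a $G$-invariant admissible family whose level sets have compact connected components. Let $Y$ be closed and $G$-bounded. Then $\cB$ is $\varepsilon$-proper along $Y$ for some $\varepsilon>0$.
\end{lemma}

\begin{proof}
Let $x\in M$. In a locally compact Hausdorff space, a compact connected component is contained in a compact open subset. We apply this to the closed set $Z_x$. It gives a relatively compact open neighborhood $V$ of $x$ in $M$ with $\partial V\cap Z_x=\emptyset$. By continuity, $\delta(x,\cdot)\ge2a$ on $\partial V$ for some $a>0$. If $x'\in V$ and $\delta(x,x')<a$, then $\delta(x',\cdot)>a$ on $\partial V$, and so $U(x',a)\subset V$.

Thus a single radius works for all points of a compact set $A$. As $\delta$ is $G$-invariant, the same radius works on $G\cdot A$.
\end{proof}

\begin{lemma}\label{family}
Let $\cF$ be a $G$-invariant vector space of Lipschitz pluriharmonic functions. Then $\cF$ contains a $G$-invariant admissible family $\cB$ with the same level sets as $\cF$.
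\end{lemma}

\begin{proof}
The sets $\{(x,y):h(x)\ne h(y)\}$, for $h\in\cF$, are open in $M\times M$. So their union is the union of countably many of them, and there is a sequence $h_j\in\cF$ with the same level sets as $\cF$. Let $A_j$ be increasing compact sets whose interiors cover $M$. By \eqref{lip} we can rescale $h_j$ so that $\osc_{\gamma A_j}h_j\le1$ for all $\gamma\in G$. Put $\cB=\{h_j\circ\gamma: j\ge1,\ \gamma\in G\}$. On $A_k$, the members with $j\ge k$ have oscillation at most $1$. Those with $j<k$ have bounded oscillation by \eqref{lip}.
\end{proof}

\subsection{Compact base}

\begin{proof}[Proof of Theorem \ref{cara}]
Let $\cB$ be the family of all pluriharmonic functions $g$ on $M$ with $|g|\le1$. It contains the real parts of all holomorphic functions bounded by $1$, so it is locally separating under either hypothesis. In particular $M$ is noncompact, by the maximum principle. The family $\cB$ is admissible and invariant under the deck group $G$, and $M$ is $G$-bounded. By Lemma \ref{proper} and Proposition \ref{hyper}, $M$ is hyperconvex.

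Let $\rho<0$ be the resulting function, and let $\varphi\ge0$ be given by Proposition \ref{strict}. Then $\varphi-\log(-\rho)$ is a continuous strictly plurisubharmonic exhaustion. Hence $M$ is Stein by (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{ample}]
The Stein manifold $M$ has a complete K\"ahler metric. By Proposition \ref{strict} and Richberg's regularization \cite{Ric}, it also has a smooth bounded strictly plurisubharmonic function. On a manifold with these two properties, the $L^2$ holomorphic forms of top degree generate $1$-jets at every point, so the Bergman metric is nondegenerate; see \cite[Proposition 2.3]{Che} or the proof of \cite[Proposition 1.7]{WY}.

The Bergman kernel is invariant under all automorphisms. Its inverse therefore descends to a metric on $K_X$ with positive curvature, and $K_X$ is ample by Kodaira's theorem.
\end{proof}

\subsection{Noncompact base}

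Theorem \ref{main} follows from the next statement. Take for $G$ the deck group, and for $\rho$ the lift of a plurisubharmonic exhaustion of the base.

\begin{theorem}\label{main'}
Let $G$ be a group of automorphisms of $M$. Suppose that there is a $G$-invariant $\rho\in\PSH(M)$ such that $\{\rho\le c\}$ is $G$-bounded for every $c\in\mathbb R$.
\begin{enumerate}
\item If the level sets of the Lipschitz pluriharmonic functions have compact connected components, then $M$ is weakly $1$-complete. If these level sets are discrete, then $M$ is Stein.
\item If the level sets of the Lipschitz holomorphic functions have compact connected components, then $M$ is holomorphically convex.
\end{enumerate}
\end{theorem}

\begin{proof}
If $M$ is compact, it is weakly $1$-complete and holomorphically convex, and it has no locally separating pluriharmonic family. So we assume that $M$ is noncompact.

(1) Apply Lemma \ref{family} to the space of all Lipschitz pluriharmonic functions, and let $\cB$ be the resulting family. For a compact set $K$, the hull $\widehat K$ lies in $\{\rho\le\max_K\rho\}$, so it is $G$-bounded. By Lemma \ref{proper} and Proposition \ref{hull}, $\widehat K$ is compact. Lemma \ref{exh} gives an exhaustion $u\in\PSH(M)$. If the level sets are discrete, we add to $u$ the function $\varphi$ of Proposition \ref{strict} and conclude by (c).

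(2) Let $\cF$ be the space of Lipschitz holomorphic functions. Its level sets are analytic. Call their connected components \textit{leaves}; they are compact by hypothesis. The argument in (1), applied to the real parts of the members of $\cF$, gives an exhaustion $u\in\PSH(M)$. By the maximum principle $u$ is constant on each leaf, so $\Omega_c=\{u<c\}$ is a union of leaves.

Near the compact set $\overline\Omega_c\times\overline\Omega_c$, the analytic set $\{(x,y):f(x)=f(y)\text{ for all } f\in\cF\}$ is defined by finitely many $f_1,\dots,f_N\in\cF$. The connected components of the fibers of $(f_1,\dots,f_N):\Omega_c\to\bC^N$ are then exactly the leaves in $\Omega_c$.

We now use the Stein factorization theorem \cite{Car}. It says that if the fibers of a holomorphic map have compact connected components, then the space of these components, with the direct image structure sheaf, is a complex space, and the quotient map is proper. The quotients of the sets $\Omega_c$ increase with $c$, each being open in the next. Their union is a complex space $S$, with a proper surjective holomorphic map $q:M\to S$ whose fibers are the leaves and which satisfies $q_*\cO_M=\cO_S$.

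The action of $G$ descends to $S$. The members of $\cF$ descend to Lipschitz holomorphic functions on $S$. These are locally separating, because the components of an analytic set form a locally finite family and $q$ is proper. The function $\rho$ is constant on leaves, so it descends to a continuous invariant function $\rho_S$ with $G$-bounded sublevel sets.

We check that $\rho_S$ is plurisubharmonic. Let $\alpha:\Delta\to S$ be a holomorphic disk, let $\Delta'\Subset\Delta$ be a smaller disk, and let $k$ be harmonic near $\overline{\Delta'}$. The pull-back of $\rho_S\circ\alpha-k$ to the connected complex space $M\times_S\Delta'$ is plurisubharmonic. So $\rho_S\circ\alpha-k$ obeys the maximum principle on $\Delta'$. Hence $\rho_S\circ\alpha$ is subharmonic, and (a) applies.

By (1), $S$ is Stein. Since $q$ is proper, $M$ is holomorphically convex.
\end{proof}

\subsection{Applications and sharpness}

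\begin{corollary}\label{mixed}
Let $\pi:M\to M_1$ be a Galois covering of a holomorphically convex complex space, and let $r:M_1\to S_1$ be the Remmert reduction. Suppose that the bounded holomorphic functions on $M$ are locally separating on each fiber of $r\circ\pi$. Then $M$ is Stein.
\end{corollary}

\begin{proof}
The base $M_1$ is weakly $1$-complete. Holomorphic functions lifted from the Stein space $S_1$ are invariant, hence Lipschitz, and their level sets are the fibers of $r\circ\pi$. Together with the bounded holomorphic functions they form a locally separating family. Now apply Theorem \ref{main}(1).
\end{proof}

\noindent
For example, let $M$ be the universal covering of a projective manifold $X$. Let $M_1$ be the covering defined by the intersection of the kernels of all reductive representations $\pi_1(X)\to\mathrm{GL}_N(\bC)$, for a fixed $N$. It is holomorphically convex by \cite{Eys}, so the corollary applies to this pair.

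\begin{corollary}\label{banach}
Let $M$ be a Galois covering of a compact complex space, with deck group $G$. Let $G$ act by affine isometries on a real Banach space $B$. Suppose that there is a continuous equivariant map $F:M\to B$ with discrete fibers, such that $\ell\circ F$ is pluriharmonic for all $\ell\in B^*$. Then $M$ is Stein.
\end{corollary}

\begin{proof}
For compact $A$ and $\gamma\in G$ we have $\osc_{\gamma A}(\ell\circ F)\le\|\ell\|\operatorname{diam}F(A)$. So the functions $\ell\circ F$ are Lipschitz. Their level sets are the fibers of $F$, and Theorem \ref{main}(1) applies.
\end{proof}

\noindent
When $B$ is a Hilbert space, $\|F\|^2$ supplies the positivity directly, as in the case of the Albanese map. Corollary \ref{banach} makes no convexity assumption on the norm.

\begin{remark}
Three examples show the limits of these statements.
\begin{enumerate}
\item The manifold $\bC^2\setminus\{0\}$ covers a Hopf surface and is not Stein. Its coordinate functions separate points and have exponential growth for a lifted metric. So the Lipschitz condition in Theorem \ref{main} cannot be relaxed to exponential growth.
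\item The covering $\bC^n$ of a torus satisfies the hypothesis of Theorem \ref{main}(1) and is not hyperconvex. So boundedness is needed for hyperconvexity in Theorem \ref{cara}.
\item Some infinite cyclic coverings of complex tori are Cousin groups, with no nonconstant holomorphic function. Such a covering has a proper Lipschitz pluriharmonic function. So pluriharmonic functions cannot replace holomorphic ones in Theorem \ref{main}(2).
\end{enumerate}
\end{remark}

\end{document}
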